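# Planted points in subspaces of almost full dimension, and natural cohomology of Steiner bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that general rank-one matrices planted in a general subspace of $a\times b$ matrices can be recovered in polynomial time up to dimension $(1-\varepsilon)(a-1)(b-1)$, for every fixed $\varepsilon>0$. The identifiability threshold is $(a-1)(b-1)$, and the best previous guarantee reached half of it. We prove a version for arbitrary varieties, which solves a problem posed by Dastidar, Weicht and Wein. We also prove the conjecture of Coskun, Huizenga and Smith that general Steiner bundles have natural cohomology. Each proof computes a Hilbert function by passing to a smaller ambient space.

## 1. Introduction

We work over $\mathbb C$. Let $V$ be a vector space of dimension $N$, and let $X\subsetneq V$ be an irreducible closed cone spanning $V$. A subspace $L\subset V$ has *type* $(R,s)$ if it is spanned by $R$ independent vectors whose first $s$ members, the *planted points* $p_1,\dots,p_s$, lie in $X$. "General" refers to a dense Zariski open subset of $X^s\times V^{R-s}$.

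If $R\le N-\dim X$, a general such $L$ contains no other points of $X$, up to scale. The problem is to recover the planted points from an arbitrary basis of $L$. It is a basic step in tensor decomposition. As in [JLV], running time counts arithmetic operations and allows a call to matrix diagonalization.

### Previous results

- Johnston, Lovitz and Vijayaraghavan [JLV], building on the FOOBI algorithm of De Lathauwer, Castaing and Cardoso, solve the problem for rank-one $a\times b$ matrices when $R\le\frac14(a-1)(b-1)$. They also treat other varieties, with a bound that never exceeds $(N+1)/2$.
- Dastidar, Weicht and Wein [DWW] improve the matrix bound to $R\le\frac12(a-1)(b-2)$. They show that the algorithm of [JLV] breaks down for $R>ab/\sqrt2+1$.
- Derksen, Johnston and Lovitz [DJL] reach $R=(1-\varepsilon)N$ using higher levels of the Nullstellensatz hierarchy, but only for $s=0$, where the task is to certify that $L\cap X=0$. The extension to $s>0$ is posed as an open problem in [DWW, §1.3].
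- Telen and Vannieuwenhoven [TV, Theorem 1.1] obtain polynomial time for matrices with $s=R\le(1-\varepsilon)(a-1)(b-1)$, conditionally on a conjecture about multigraded regularity.

### New results

For $L\subset A\otimes B$, let $H_L$ be the bigraded Hilbert function of $\operatorname{Sym}(A^*\oplus B^*)$ modulo the ideal generated by the bilinear forms $L^\perp$.

**Theorem A.** *Let $a=\dim A$, $b=\dim B$ and $d$ be at least $2$, and let $X\subset A\otimes B$ be the cone of matrices of rank at most one. Suppose that*
$$R\le (a-1)\bigl(b-\lceil b/d\rceil\bigr).$$
*This holds whenever $R\le(1-\frac1d)(a-1)(b-1)$. Then a general $L$ of type $(R,s)$ satisfies $H_L(d,1)=s$. Conversely, $H_L(d,1)=s$ forces $R\le(1-\frac1d)ab$.*

**Theorem B.** *Let $X$ be arbitrary, with Hilbert function $h_X$ and with ideal $I\subset S=\operatorname{Sym}V^*$ generated in degrees at most $e$. Suppose that, for some $t\ge2$,*
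$$h_X(t)<\binom{N-R+t-1}{t}.$$
*Let $0\le s\le R$ and $k\ge(e-1)t^2$. Then a general $L$ of type $(R,s)$ satisfies*
$$\dim\bigl(S/(I+(L^\perp))\bigr)_k=s.$$

The numerical hypothesis is the one used for $s=0$ in [DJL, Theorem 1.9], with $R+1$ in place of $R$.

**Corollary.** *Fix $0<\varepsilon<1$ and $m\ge2$.*

1. *General planted rank-one matrices can be recovered in time $(ab)^{O(1/\varepsilon)}$ whenever $s\le R\le(1-\varepsilon)(a-1)(b-1)$.*
2. *Let $X$ be the cone of rank-one tensors in $(\mathbb C^n)^{\otimes m}$, of powers in $S^m\mathbb C^n$, of decomposable vectors in $\Lambda^m\mathbb C^n$, or of $n\times n$ matrices of rank at most a fixed bound. For large $n$, general planted points can be recovered in polynomial time whenever $s\le R\le(1-\varepsilon)N$.*
3. *A general tensor of rank $R$ can be decomposed in polynomial time in each of these cases:*
   - *format $a\times b\times c$, with $R\le\min\{c,(1-\varepsilon)(a-1)(b-1)\}$;*
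   - *order $2m$ on $\mathbb C^n$, with $n$ large and $R\le(1-\varepsilon)n^m$;*
   - *symmetric of order $2m$ on $\mathbb C^n$, with $n$ large and $R\le(1-\varepsilon)\binom{n+m-1}{m}$.*

For $s=0$ we determine $H_L(d,1)$ exactly. A *Steiner bundle* of rank $\rho\ge n$ on $\mathbb P^n$ is a vector bundle with a presentation
$$0\to\mathcal O(-1)^b\to\mathcal O^{b+\rho}\to\mathcal V\to0.$$
Coskun, Huizenga and Smith [CHS, Conjecture 1.4] conjectured that the general one has *natural cohomology*, meaning that each twist has at most one nonzero cohomology group. They proved this when $n$ divides $\rho$, and after multiplying $(b,\rho)$ by a sufficiently large integer. The case $n=2$ follows from work of Göttsche and Hirschowitz, and Ellia and Hirschowitz studied the twist $\mathcal V^*(1)$; see [CHS, §1].

**Theorem C.** *For all $b\ge1$ and $\rho\ge n\ge1$, the general Steiner bundle has natural cohomology.*

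We do not prove the exact regularity formula conjectured in [TV]. Theorem A gives its leading term and its consequence for complexity. We also do not address robustness to noise.

### Method

Maican [Ma, Lemma 4.1 and Proposition 4.2] computes the Hilbert function of a finite multiprojective scheme by replacing one factor of the ambient space with the projection $Z$ of the scheme. The Künneth formula shows that nothing is lost in suitable degrees, and the Hilbert function becomes a sum over the components of $Z$.

For Theorem A we use a similar decomposition, with $Z$ a disjoint union of small linear spaces containing the projection. In Theorem B the ambient space is replaced by a union of low-dimensional spans of planted points. In Theorem C the second factor is replaced by an elliptic curve.

## 2. Two standard lemmas

**Lemma 1.** *If $R\le N-\dim X$ and $L$ is general of type $(R,s)$, then the scheme $\mathbb PL\cap\mathbb PX$ consists of the $s$ planted points and is reduced.*

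*Proof.* Put $c=N-\dim X$, and let $\Lambda\subset V$ be a general subspace of dimension $c+1$. By Bertini's theorem and the general position theorem [ACGH, III.1], the scheme $\Sigma=\mathbb P\Lambda\cap\mathbb PX$ is finite and reduced. It has at least $c+1$ points, and any $c+1$ of them are independent.

Let $L$ be spanned by $s$ points of $\Sigma$ and $R-s$ general vectors of $\Lambda$. Since $R\le c$, it contains no other point of $\Sigma$. So $\mathbb PL\cap\mathbb PX$ has length $s$.

Being finite of length at most $s$ is an open condition on the spanning vectors, and the intersection always contains the $s$ planted points. ∎

**Lemma 2.** *Let $n,e,b\ge1$, and let $\varphi:\mathcal O(-e)^m\to\mathcal O^b$ be a map on $\mathbb P^n$ whose cokernel $\mathcal M$ has finite, possibly empty, support. Then the natural map*
$$\operatorname{coker}H^0(\varphi(k))\longrightarrow H^0(\mathcal M(k))$$
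*is injective for $k\ge e(b+n)-n$.*

*Proof.* The Buchsbaum–Rim complex $C_\bullet$ of $\varphi$ [Ei, A2.6] begins with $\varphi:C_1\to C_0$. For $i\ge2$, the term $C_i$ is a sum of copies of $\mathcal O(-e(b+i-1))$. The complex is exact wherever $\varphi$ is surjective. Its homology sheaves therefore have finite support, and so $\mathbb H^0(C_\bullet(k))=H^0(\mathcal M(k))$.

The hypercohomology spectral sequence $E_1^{-i,q}=H^q(C_i(k))$ has only the rows $q=0$ and $q=n$, and $E_2^{0,0}=\operatorname{coker}H^0(\varphi(k))$. The only later differential that can reach this term starts from a subquotient of $H^n(C_{n+1}(k))$. That group vanishes when $k-e(b+n)\ge-n$. Hence $E_2^{0,0}=E_\infty^{0,0}$, which injects into $\mathbb H^0$. ∎

## 3. Proof of Theorem A

In this section $S=\operatorname{Sym}A^*$. Define the graded module
$$M(L)=\operatorname{coker}\bigl(S(-1)\otimes L^\perp\to S\otimes B^*\bigr).$$
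Then $H_L(d,1)=\dim M(L)_d$, and the dual of $M(L)_d$ is
$$\Pi=(S^dA\otimes B)\cap(A^{\otimes(d-1)}\otimes L).\tag{1}$$

Write $p_i=u_i\otimes v_i$. The tensors $u_i^{\otimes d}\otimes v_i$ lie in $\Pi$. They are independent, because contracting $d-1$ factors with a general linear form gives nonzero multiples of the $p_i$. Thus $H_L(d,1)\ge s$ always.

The function $H_L(d,1)$ is upper semicontinuous on the irreducible variety of independent spanning tuples. It therefore suffices to find one $L$ of type $(R,s)$ with $H_L(d,1)\le s$.

**One block.** Suppose that $1\le b\le d$ and $R\le(a-1)(b-1)$. If $b=1$, then $L=0$ and $M(L)_d=0$.

If $b\ge2$, take $L$ general, and let $\mathcal M$ be the sheaf associated with $M(L)$ on $\mathbb PA$. The scheme $\operatorname{Proj}\operatorname{Sym}\mathcal M$ is the zero scheme of $L^\perp$ in $\mathbb PA\times\mathbb PB$. By Lemma 1 it consists of $s$ reduced points, and their projections $[u_i]$ are distinct.

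It follows that $\mathcal M$ is supported at the $[u_i]$ and has one-dimensional fibres there. Near such a point, $\mathcal M\cong\mathcal O/\mathfrak a$ by Nakayama's lemma. Then $\operatorname{Proj}\operatorname{Sym}\mathcal M\cong\operatorname{Spec}(\mathcal O/\mathfrak a)$, so $\mathfrak a$ is the maximal ideal. Thus $\mathcal M$ has length $s$. Since $d\ge b$, Lemma 2 with $e=1$ gives $\dim M(L)_d\le s$.

**Many blocks.** For arbitrary $b$, put $q=\lceil b/d\rceil$ and write $B=B_1\oplus\dots\oplus B_q$ with $1\le b_j=\dim B_j\le d$. Since
$$\sum_j(a-1)(b_j-1)=(a-1)(b-q)\ge R,$$
we can write $R=\sum R_j$ and $s=\sum s_j$ with $0\le s_j\le R_j\le(a-1)(b_j-1)$. Choose $L_j\subset A\otimes B_j$ general of type $(R_j,s_j)$. Then $L=\bigoplus L_j$ has type $(R,s)$.

The planted points now lie in $W=\mathbb PA\times Z$, where $Z=\bigsqcup\mathbb PB_j$. By the Künneth formula, restriction to $W$ is an isomorphism
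$$H^0(\mathbb PA\times\mathbb PB,\mathcal O(d,1))\cong\bigoplus_j S_d\otimes B_j^*.$$
The equations respect this decomposition: $L^\perp=\bigoplus L_j^\perp$, where $L_j^\perp$ is taken inside $A^*\otimes B_j^*$. Hence $M(L)=\bigoplus M(L_j)$, and
$$H_L(d,1)=\sum_jH_{L_j}(d,1)\le\sum_js_j=s.$$

The simpler sufficient condition follows from $\lceil b/d\rceil\le(b+d-1)/d$.

**The converse.** Put $D=\dim S_{d-1}\ge a$. Counting generators and relations gives
$$H_L(d,1)\ge b\dim S_d-(ab-R)D=D\Bigl(R-\bigl(1-\tfrac1d\bigr)(a-1)b\Bigr).\tag{2}$$
If $H_L(d,1)=s\le R$, then
$$\bigl(1-\tfrac1a\bigr)R\le\bigl(1-\tfrac1D\bigr)R\le\bigl(1-\tfrac1d\bigr)(a-1)b.$$
So $R\le(1-\frac1d)ab$. ∎

## 4. Proof of Theorem B

Here $S=\operatorname{Sym}V^*$. We have $e\ge2$, because $X$ spans $V$ and $X\ne V$. The dual of $(S/(I+(L^\perp)))_k$ is
$$\Pi_k(L)=I_k^\perp\cap S^kL.\tag{3}$$
It contains the independent tensors $p_1^{\otimes k},\dots,p_s^{\otimes k}$. By semicontinuity, it suffices to find one $L$ of type $(R,s)$ with $\dim\Pi_k(L)=s$.

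Put $r=R+1$. The hypothesis reads
$$h_X(t)<\binom{N-r+t}{t}.\tag{4}$$
Noether normalization gives $h_X(t)\ge\binom{\dim X+t-1}{t}$. Therefore $r\le N-\dim X$.

Choose general points $p_1,\dots,p_N\in X$. They form a basis of $V$; let $x_1,\dots,x_N$ be the dual basis. For $T\subset[N]=\{1,\dots,N\}$, write
$$x_T=\prod_{i\in T}x_i,\qquad L_T=\langle p_i:i\in T\rangle.$$
By Lemma 1, whenever $1\le|T|\le r$, the forms in $I_e$ cut out exactly the reduced coordinate points of $\mathbb PL_T$. Set
$$Q=S/\bigl(I+(x_{r+1},\dots,x_N)\bigr).$$
Call a monomial in $x_1,\dots,x_r$ *mixed* if it involves at least two variables. Steps 1–3 show that every mixed monomial of degree $k$ vanishes in $Q$.

**Step 1: squarefree monomials of degree $t$ vanish in $Q$.** We may assume $t\le r$. Take disjoint sets $T,J\subset[N]$ with $|T|=t$ and $|J|=N-r$, and consider the condition
$$x_T\in I+(x_j:j\in J).\tag{5}$$
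It defines a constructible set of bases in the irreducible variety $X^N$. Permuting the $N$ points permutes these sets transitively. So a general basis satisfies (5) either for every pair $(T,J)$ or for none.

Suppose it satisfies (5) for none. Fix $\Omega\subset[N]$ of size $N-r+t$, and consider a relation
$$\sum_{T\subset\Omega,\ |T|=t}c_Tx_T\in I.$$
For a given $T$, every other monomial in this sum involves a variable indexed by $J=\Omega\setminus T$. Thus $c_T\ne0$ would imply (5). The $\binom{N-r+t}{t}$ monomials $x_T$ are therefore independent modulo $I$, contradicting (4).

Hence (5) holds for every pair. Taking $J=\{r+1,\dots,N\}$ proves the claim.

This step replaces the ambient space by the union of the coordinate subspaces $\mathbb PL_T$ with $|T|<t$. We can now apply Lemma 2 in dimensions bounded in terms of $t$.

**Step 2: products of mixed monomials vanish.** Put $g=(e-1)t\ge2$. Let $\mathfrak n\subset Q$ be the ideal generated by the mixed monomials of degree $g$. We claim that $\mathfrak n^t=0$.

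Let $F_j\subset Q$ be the ideal generated by the $x_T$ with $T\subset[r]$ and $|T|=j$. Then $F_0=Q$, and $F_t=0$ by Step 1. It suffices to prove
$$\mathfrak nF_j\subset F_{j+1}\qquad(0\le j<t).$$

Let $w$ be mixed of degree $g$, and let $|T|=j$. If $w$ involves a variable outside $T$, then $wx_T\in F_{j+1}$.

Otherwise $j\ge2$, and $w$ is a form on $\mathbb PL_T=\mathbb P^{j-1}$ vanishing at the coordinate points. Apply Lemma 2 to the forms $I_e$ on this space, with $b=1$ and $n=j-1$. Since $g\ge(e-1)j+1$, it gives
$$w\in I+(x_l:l\notin T).$$
So again $wx_T\in F_{j+1}$.

**Step 3: mixed monomials of degree $k$ vanish.** We have $k\ge tg$, and hence $k\ge2t(e-1)\ge2t+e-2$. Let $w$ be mixed of degree $k$.

*Case 1: every exponent of $w$ is at most $k-t$.* Write $w=x_{i_1}\cdots x_{i_k}$ with $i_1\le\dots\le i_k$. For $1\le j\le t$, pair position $j$ with position $k-t+j$. These pairs are disjoint. Each contains two different variables, since otherwise some exponent would exceed $k-t$. Adding $g-2$ unused factors to each pair shows that $w\in\mathfrak n^t=0$.

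*Case 2: some $x_i$ has exponent $k-\nu$ with $1\le\nu<t$.* We use descending induction on $\nu$. Choose $j\ne i$ such that $x_j$ divides $w$.

Near $[p_i]\in\mathbb PL_{[r]}$, the forms $I_e$ cut out a reduced point. Their differentials therefore span the cotangent space there. This gives a relation
$$x_i^{e-1}x_j=f\quad\text{in }Q,$$
where $f$ is a form of degree $e$ whose degree in $x_i$ is at most $e-2$.

Since $k-\nu\ge e-1$, we may substitute this relation into $w$. We obtain a combination of monomials with $x_i$-exponent $k-\nu'$, where $\nu<\nu'\le\nu+e-1$. If $\nu'<t$, such a monomial vanishes by induction. If $\nu'\ge t$, its $x_i$-exponent is at most $k-t$, and every other exponent is at most
$$\nu'\le t+e-2\le k-t.$$
It then vanishes by Case 1.

Thus $Q_k$ is spanned by $x_1^k,\dots,x_r^k$. Consequently
$$\Pi_k(L_{[r]})=\langle p_1^{\otimes k},\dots,p_r^{\otimes k}\rangle.$$

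**Step 4: arbitrary $s$.** The subspace
$$L=\langle p_1,\dots,p_s,\ p_{s+1}-p_r,\dots,p_R-p_r\rangle$$
has type $(R,s)$. It is the kernel of $\lambda=x_{s+1}+\dots+x_r$ on $L_{[r]}$.

An element of $\Pi_k(L)\subset\Pi_k(L_{[r]})$ has the form $\sum_{i\le r}c_ip_i^{\otimes k}$, and its contraction with $\lambda$ vanishes. That contraction is $\sum_{i>s}c_ip_i^{\otimes(k-1)}$, so $c_i=0$ for $i>s$. Hence $\dim\Pi_k(L)=s$. ∎

## 5. The algorithm and proof of the Corollary

Given a basis of $L$, and equations of $X$ in the case of Theorem B, compute the space (1) or (3) by linear algebra. The theorems show that it equals
$$\Pi=\langle y_i^{\otimes(k-1)}\otimes p_i:1\le i\le s\rangle.$$
Here $(y_i,k)=(u_i,d)$ in Theorem A, and $y_i=p_i$ in Theorem B.

Let $\ell_0,\ell_1$ be two coordinate functions on the space containing the $y_i$. For general input, $\ell_0(y_i)\ne0$ and the ratios $\ell_1(y_i)/\ell_0(y_i)$ are distinct. Contract the first $k-1$ factors with $\ell_0^{\otimes(k-1)}$ and with $\ell_0^{\otimes(k-2)}\otimes\ell_1$. This gives two maps $\psi_0,\psi_1:\Pi\to V$.

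The map $\psi_0$ is an isomorphism onto $\langle p_1,\dots,p_s\rangle$, and
$$\psi_1\psi_0^{-1}(p_i)=\frac{\ell_1(y_i)}{\ell_0(y_i)}\,p_i.$$
One diagonalization recovers the $p_i$ up to scale. This last step is the usual eigenvector method, used in similar forms in [JLV] and [TV]. The total cost is $N^{O(k)}$.

*Part 1.* Take $d=\lceil1/\varepsilon\rceil$ in Theorem A.

*Part 2.* The first three cones have ideals generated by quadrics. The ideal of the fourth is generated by minors of a fixed size. Each cone is parametrized by forms of a fixed degree $m\ge2$ in $\nu$ variables, where $\nu^m\le CN$ for a constant $C$. For matrices of bounded rank we use $m=2$.

Fix $t\ge2$ with $t!>(2^mC/\varepsilon)^t$. For large $n$ we have $\nu\ge mt$. Pulling forms back along the parametrization then gives
$$h_X(t)\le\binom{\nu+mt-1}{mt}\le\frac{(2\nu)^{mt}}{(mt)!}\le\frac{(2^mCN)^t}{(t!)^2}<\frac{(\varepsilon N)^t}{t!}\le\binom{N-R+t-1}{t}.$$
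So Theorem B applies with $k$ independent of $n$.

*Part 3.* Group the factors to write the tensor as $\sum_{i\le R}p_i\otimes w_i$. Here $p_i$ consists of the first two factors in the first case, and of the first $m$ factors in the other two.

The $w_i$ are independent under the stated bounds. The column space of this flattening is therefore a general subspace of type $(R,R)$. Recover the $p_i$ by part 1 or 2, solve linearly for the $w_i$, and factor the resulting rank-one terms. ∎

## 6. Proof of Theorem C

Let $S=\mathbb C[x_0,\dots,x_n]$. A $b\times(b+\rho)$ matrix $\Phi$ of linear forms induces maps
$$\Phi_d:S_{d-1}^{\,b+\rho}\longrightarrow S_d^{\,b}.$$
The dimension of the source minus that of the target is
$$\binom{n+d-1}{d}\Bigl(\frac{d\rho}{n}-b\Bigr).\tag{6}$$

**Reduction to one matrix.** The dual of a Steiner bundle fits into an exact sequence
$$0\to\mathcal V^*(d-1)\to\mathcal O(d-1)^{b+\rho}\xrightarrow{\ \Phi\ }\mathcal O(d)^b\to0.$$
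For $d<0$, only $H^n(\mathcal V^*(d-1))$ can be nonzero. For $d\ge0$, the only possible groups are $H^0=\ker\Phi_d$ and $H^1=\operatorname{coker}\Phi_d$. By Serre duality, $\mathcal V$ has natural cohomology if every $\Phi_d$ has maximal rank.

Put $d_0=\lceil bn/\rho\rceil$. By (6), maximal rank in degree $d_0$ means surjectivity, and surjectivity persists in higher degrees. So only finitely many open conditions are involved. It suffices to exhibit one $\Phi$ for which all the $\Phi_d$ have maximal rank.

**The case $\rho=n$.** This case is known [CHS]. Take the band matrix whose rows are the successive shifts of $(x_0,\dots,x_n)$. It has rank $b$ at every point of $\mathbb P^n$. By Lemma 2, $\Phi_d$ is surjective for $d\ge b$. By (6), $\Phi_b$ is bijective. Multiplying by powers of $x_0$ then shows that $\Phi_d$ is injective for $d\le b$.

**The case $\rho>n$.** Let $C$ be an elliptic curve. We use three standard facts.

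- Semistable bundles on $C$ exist in every positive rank and every degree [At, Tu].
- In characteristic zero, symmetric powers of a semistable bundle on a smooth projective curve are semistable [La, §6.4].
- A semistable bundle on $C$ of negative slope has $H^0=0$. By Serre duality, one of positive slope has $H^1=0$.

Choose a semistable bundle $G$ of rank $n$ and degree $\rho$. Its slope exceeds $1$, so $H^1(G(-p))=0$ for every $p\in C$. Hence $G$ is globally generated.

The $(n+1)$-tuples of sections that fail to span a given fibre have codimension two. Since $C$ is a curve, a general tuple spans every fibre. We obtain an exact sequence
$$0\to K\xrightarrow{\ \lambda\ }S_1\otimes\mathcal O_C\to G\to0.$$
Here $K$ is a line bundle of degree $-\rho$, and $\lambda=\sum_i x_i\otimes\lambda_i$ with $\lambda_i:K\to\mathcal O_C$. Hein [He] used such sequences to prove semistability of syzygy bundles.

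We may view $\lambda$ as the equation of a divisor in $\mathbb P^n\times C$. Multiplication by it gives, for every $d\ge1$, an exact sequence
$$0\to S_{d-1}\otimes K\to S_d\otimes\mathcal O_C\to \operatorname{Sym}^dG\to0.$$

Tensor with a line bundle $E$ of degree $-b$. Then $H^0(E)=0$, $h^1(E)=b$ and $h^1(K\otimes E)=b+\rho$. Taking cohomology gives
$$0\to H^0(\operatorname{Sym}^dG\otimes E)\to S_{d-1}\otimes H^1(K\otimes E)\to S_d\otimes H^1(E)\to H^1(\operatorname{Sym}^dG\otimes E)\to0.$$
The middle map is $\Phi_d$ for the $b\times(b+\rho)$ matrix
$$\Phi=\sum_i x_i\,H^1(\lambda_i\otimes\mathrm{id}_E),$$
which does not depend on $d$. By Serre duality, its transpose is a multiplication map of the kind that defines generalized Schwarzenberger bundles; compare [LS].

The bundle $\operatorname{Sym}^dG\otimes E$ is semistable of slope $d\rho/n-b$. If this slope is negative, $\Phi_d$ is injective. If it is positive, $\Phi_d$ is surjective.

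The slope is zero for at most one value of $d$. For that value, a nonzero section would make $E^{-1}$ a Jordan–Hölder factor of $\operatorname{Sym}^dG$. There are only finitely many such factors, so we can choose $E$ to avoid them. Then $H^0=0$, and Riemann–Roch gives $H^1=0$.

Thus every $\Phi_d$ has maximal rank. ∎

In the notation of Theorem A, take $n=a-1$ and $b+\rho=ab-R$. We conclude that a general $L\subset A\otimes B$ of dimension $R\le(a-1)(b-1)$ satisfies, for every $d\ge1$,
$$H_L(d,1)=\binom{a+d-2}{d-1}\,\max\Bigl\{0,\ R-\bigl(1-\tfrac1d\bigr)(a-1)b\Bigr\}.$$
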